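\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dint}{\delta^{\ZZ}}
\newcommand{\dcov}{\delta^{\mathrm{cov}}}
\newcommand{\dnear}{\delta^{\mathrm{near}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Decomposition thresholds of hypergraphs, tight cycles and Euler tours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tight Euler tour in a $k$-uniform hypergraph is a closed tight walk which uses every edge exactly once. We prove that, for $k\ge4$, minimum codegree $(1/2+o(1))n$ forces such a tour whenever all vertex degrees are divisible by $k$. The constant $1/2$ is optimal, and the best previous bound was $2/3$. This settles the remaining cases of a conjecture of Glock, Joos, K\"uhn and Osthus, which is known to fail for $k=3$. More precisely, for $k\ge4$ and $\ell\ge2k^2$, the decomposition threshold of the tight cycle $C^k_\ell$ equals its fractional decomposition threshold, and it equals $1/2$ if $k$ divides $\ell$.

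We derive this from a theorem about arbitrary uniform hypergraphs $F$: a codegree bound which forces both fractional and integer-weighted $F$-decompositions also forces genuine $F$-decompositions.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ and $H$ be graphs. An \emph{$F$-decomposition} of $H$ is a partition of its edges into copies of~$F$. How large must the minimum degree of $H$ be for the obvious divisibility conditions to guarantee one? The answer, divided by the order of $H$, is the \emph{decomposition threshold} $\delta_F$. Barber, K\"uhn, Lo and Osthus~\cite{BKLO} showed that $\delta_{C_4}=2/3$ and that $\delta_{C_\ell}=1/2$ for even $\ell\ge6$. Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO} found $\delta_F$ for all bipartite graphs $F$, and for the other graphs they bounded it in terms of its fractional relaxation and $\chi(F)$.

This paper is about the same question for \emph{$k$-graphs}, that is, $k$-uniform hypergraphs. We first reduce it to two linear problems, for every $F$. We then turn to tight cycles and Euler tours.

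\subsection{Decomposition thresholds}

For a $k$-graph $H$ and a vertex set $S$, let $\deg_H(S)$ be the number of edges containing $S$. The \emph{minimum codegree} $\delta(H)$ and the \emph{maximum codegree} $\Delta(H)$ are the extreme values of $\deg_H(S)$ over all $(k-1)$-sets. The \emph{threshold} of a property is the infimum of all $d\ge0$ such that, for all large $n$, every $n$-vertex $k$-graph $H$ with $\delta(H)\ge dn$ has the property.

Given a $k$-graph $F$ and $0\le i<k$, let $g_i$ be the greatest common divisor of the degrees of the $i$-sets in $F$. We say that $H$ is \emph{$F$-divisible} if $g_{|S|}$ divides $\deg_H(S)$ whenever $|S|<k$. Suppose that the copies of $F$ in $H$ are weighted so that each edge of $H$ receives total weight one. The weighting is a \emph{fractional $F$-decomposition} if the weights are non-negative reals, and an \emph{integral $F$-decomposition} if they are integers of either sign. We consider the thresholds of four properties:
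\begin{itemize}[leftmargin=4em]
\item[$\delta_F$:] if $H$ is $F$-divisible, then it has an $F$-decomposition;
\item[$\dint_F$:] if $H$ is $F$-divisible, then it has an integral $F$-decomposition;
\item[$\delta^*_F$:] $H$ has a fractional $F$-decomposition;
\item[$\dcov_F$:] every edge of $H$ lies in a copy of $F$.
\end{itemize}
Clearly $\dint_F\le\delta_F$ and $\dcov_F\le\delta^*_F$.

After Keevash~\cite{K1} established the existence of designs, Glock, K\"uhn, Lo and Osthus~\cite{GKLO} proved that $\delta_F<1$ for every $F$. For the complete $k$-graph $F=K^k_q$, Henderson and Postle~\cite{HP} obtained $\delta_F\le\max\{\delta^*_F,1-c_k/\binom q{k-1}\}$ for some $c_k>0$. Our first result applies to every $F$, and its second term is itself a lower bound for $\delta_F$.

\begin{theorem}\label{thm:general}
Let $k\ge2$ and let $F$ be a $k$-graph with at least two edges. Then
\[\max\{\delta_F,\dcov_F\}=\max\{\delta^*_F,\dint_F\}.\]
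In particular, $\delta_F\le\max\{\delta^*_F,\dint_F\}$, with equality if $\dcov_F\le\delta_F$.
\end{theorem}

For vertex-disjoint tilings, a description of the threshold by space, divisibility and covering obstacles was given by Lang~\cite{Lang}. Theorem~\ref{thm:general} can be seen as a counterpart for decompositions.

\subsection{Cycles and Euler tours in hypergraphs}

The \emph{tight cycle} $C^k_\ell$ has $\ell>k$ cyclically ordered vertices, and its edges are the intervals of $k$ vertices. A \emph{tight Euler tour} of $H$ is a cyclic sequence of vertices whose intervals of $k$ terms are the edges of $H$, each occurring once. If $H$ has such a tour, or a decomposition into tight cycles of arbitrary lengths, then its vertex degrees are divisible by $k$. Let $\delta^{(k)}_{\mathrm{Euler}}$ and $\delta^{(k)}_{\mathrm{cycle}}$ be the thresholds for the two converse implications.

Glock, Joos, K\"uhn and Osthus~\cite{GJKO} found tight Euler tours in large complete $k$-graphs, as predicted by Chung, Diaconis and Graham~\cite{CDG}, and they conjectured that $\delta^{(k)}_{\mathrm{Euler}}=1/2$ for all $k\ge3$. Piga and Sanhueza-Matamala~\cite{PS} refuted the first case by proving $\delta^{(3)}_{\mathrm{Euler}}=\delta^{(3)}_{\mathrm{cycle}}=2/3$. The best bounds for larger $k$ are the following.

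\begin{theorem}[Lo, Piga and Sanhueza-Matamala~{\cite[Theorem 1.5]{LPS}}]\label{thm:LPS}
For all $k\ge3$,
\[1/2\le\delta^{(k)}_{\mathrm{Euler}}=\delta^{(k)}_{\mathrm{cycle}}\le\inf_{\ell>k}\delta_{C^k_\ell}\le2/3.\]
\end{theorem}

They left open whether $2/3$ is sharp for $k\ge4$. We show that uniformity three is the only exception to the original conjecture.

\begin{theorem}\label{thm:euler}
For all $k\ge4$, we have $\delta^{(k)}_{\mathrm{Euler}}=\delta^{(k)}_{\mathrm{cycle}}=1/2$.
\end{theorem}

By Theorem~\ref{thm:LPS}, this is a consequence of the next result, on cycles of one fixed length.

\begin{theorem}\label{thm:cycles}
Let $k\ge3$ and $\ell\ge2k^2$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $k\ge4$, then $\delta_{C^k_\ell}=\delta^*_{C^k_\ell}$.
\item If $k\ge4$ and $k$ divides $\ell$, then $\delta_{C^k_\ell}=1/2$.
\item If $k=3$, then $\delta_{C^3_\ell}=\max\{\delta^*_{C^3_\ell},2/3\}$.
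\end{enumerate}
\end{theorem}

We do not evaluate $\delta^*_{C^k_\ell}$ when $k\nmid\ell$. In that case it is at least $1/2+1/(4(\ell-1))$ by~\cite[Proposition 2.1]{LPS}, and Joos and K\"uhn~\cite{JK} proved that it tends to $1/2$ as $\ell$ grows. Hence, for $k\ge4$ and $\ell\ge2k^2$, the threshold $\delta_{C^k_\ell}$ tends to $1/2$, and it equals $1/2$ precisely when $k$ divides $\ell$. For $k=3$, it is known that $\delta_{C^3_\ell}=2/3$ for all sufficiently large $\ell$~\cite{PS}.

\subsection{Organisation of the paper}

Section~\ref{sec:notation} contains notation and an outline of the arguments, and Section~\ref{sec:lower} contains a lower bound. In Section~\ref{sec:gadgets} we bound $\dint_F$ for tight cycles. Sections~\ref{sec:rooted} and~\ref{sec:absorption} build absorbers for an arbitrary $F$, and Section~\ref{sec:near} provides decompositions with a sparse leftover. The main theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} lists some questions.

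\section{Notation and sketches of proofs}\label{sec:notation}

We identify a $k$-graph with its edge set. For a $(k-1)$-set $S$, let $N(S)$ be the set of vertices which complete $S$ to an edge. An $n$-vertex $k$-graph is \emph{$\alpha$-intersecting} if $|N(S)\cap N(S')|\ge\alpha n$ for all $(k-1)$-sets $S,S'$. Thus $\delta(H)\ge(1/2+\gamma)n$ implies that $H$ is $2\gamma$-intersecting.

A \emph{tuple} is a sequence of $k-1$ distinct vertices. A \emph{walk of length $t$} is a sequence of $t+k-1$ vertices in which any $k$ consecutive terms form an edge. It runs from its first tuple to its last tuple, and its other terms are its \emph{inner vertices}. A \emph{path} is a walk without repeated vertices.

A \emph{$j$-vector} is an integer-valued function on the $j$-subsets of a finite set. We put $\deg_z(S)=\sum_{e\supseteq S}z(e)$, which extends $F$-divisibility to $k$-vectors. We regard $k$-graphs and $k$-uniform multigraphs as vectors. The \emph{link} of $T$ in $z$ is the vector $e\mapsto z(T\cup e)$. If $y$ and $y'$ are vectors on disjoint vertex sets, then $y\cdot y'$ is the vector $e\cup e'\mapsto y(e)y'(e')$.

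An \emph{$i$-octahedron} is a product $O=(a_1-b_1)\cdots(a_i-b_i)$, where the $2i$ vertices are distinct. The $0$-octahedron has value $1$ on the empty set. Let $y$ be a $(k-i)$-vector on vertices outside $O$. Then
\begin{equation}\label{eq:product}
\deg_{O\cdot y}(S)=O(S\cap V(O))\deg_y(S\setminus V(O))
\end{equation}
if $S$ contains exactly one vertex of each pair $\{a_j,b_j\}$, and $\deg_{O\cdot y}(S)=0$ otherwise. In particular, $O\cdot y$ is $F$-divisible if $y$ is a copy of the link of an $i$-set in an $F$-divisible vector, or an integer combination of such copies.

We write $a\ll b$ if $a>0$ is sufficiently small in terms of $b$. Throughout, $F$ is a fixed $k$-graph with at least two edges and, without loss of generality, no isolated vertices. All constants may depend on $F$.

\subsection{Sketches of the proofs of Theorems~\ref{thm:general} and~\ref{thm:cycles}}

The value $1/2$ comes from the gadgets of Han, Lo and Sanhueza-Matamala~\cite{HLS}. If $a$ and $b$ lie in an edge $e$ and $\delta(H)>n/2$, then $e-a$ and $e-b$ have a common neighbour. Through this vertex, a walk winding around $e$ can interchange $a$ and $b$. In~\cite{HLS} these transpositions are composed to produce any permutation of the winding order, and so to close up cycles of a prescribed length.

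We make use of the relations between the transpositions. An obstacle to integral decompositions is a weighting of the edges, in an abelian group, which vanishes on all copies of $C^k_\ell$. It gives each gadget a cost, and we show that this cost is governed by a function $D(a,b)$ of the two vertices alone. The relation $(13)=(12)(23)(12)$ yields $D(a,c)=D(a,b)+D(b,c)$ whenever $a,b,c$ lie in an edge. For $k\ge4$ every triple lies in an edge, and it follows that the obstacle is one of the usual divisibility conditions.

For Theorem~\ref{thm:general} we turn integral decompositions into absorbers. The splitting and elimination of repeated edges follows a scheme of Keevash~\cite{K1,K2}; see also Delcourt, Kelly and Postle~\cite{DKP}. The point of our version is that all new vertices are clones of vertices already present. By supersaturation, clones are available without any further degree condition. The vertices of the graph to be absorbed cannot be cloned, so we remove them from the defect in $k$ rounds. Finally, a theorem of Delcourt and Postle~\cite{DP} lets us assemble these absorbers into one which deals with every divisible subgraph of a sparse reservoir.

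\section{Lower bounds}\label{sec:lower}

Apart from those in the introduction, we need just one lower bound.

\begin{proposition}\label{prop:lower}
For all $3\le k<\ell$, we have $\delta^*_{C^k_\ell}\ge1/2$.
\end{proposition}

\begin{proof}
For $k\nmid\ell$ this follows from~\cite[Proposition 2.1]{LPS}. Suppose that $k\mid\ell$. As in~\cite{HLS}, let $B$ consist of $\lfloor n/2\rfloor$ of the $n$ vertices, and take all $k$-sets with an odd number of vertices in $B$. The minimum codegree is at least $\lfloor n/2\rfloor-k+1$. Add one further edge $e$.

A copy $C$ of $C^k_\ell$ splits into $k$ perfect matchings of $V(C)$. A matching which avoids $e$ shows that $|V(C)\cap B|\equiv\ell/k\pmod2$, whereas one which contains $e$ gives the opposite parity. So $e$ lies in no copy of $C^k_\ell$.
\end{proof}

\section{Gadgets and integral decompositions}\label{sec:gadgets}

The goal of this section is the following bound.

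\begin{proposition}\label{prop:integral}
Let $k\ge3$ and $\ell\ge2k^2$. Then $\dcov_{C^k_\ell}\le1/2$. Moreover, $\dint_{C^k_\ell}\le1/2$ if $k\ge4$, and $\dint_{C^k_\ell}\le2/3$ if $k=3$.
\end{proposition}

We begin with the gadget argument.

\begin{lemma}\label{lem:gadget}
Let $H$ be an $n$-vertex $k$-graph, where either $k\ge4$ and $\delta(H)>n/2$, or $k=3$ and $\delta(H)>2n/3$. Let $A$ be an abelian group. Let $f$ and $g$ be $A$-valued functions on the edges and the tuples, respectively, such that
\[f(\{v_1,\dots,v_k\})=g(v_2,\dots,v_k)-g(v_1,\dots,v_{k-1})\]
for every ordering of every edge. Then there is $\omega\colon V(H)\to A$ with $k\omega=0$ and $f(e)=\sum_{v\in e}\omega(v)$ for all $e\in H$.
\end{lemma}

\begin{proof}
For an ordering $\mathbf v=(v_1,\dots,v_k)$ of an edge $e$, put $\Gamma(\mathbf v)=g(v_1,\dots,v_{k-1})$. By assumption,
\begin{equation}\label{eq:rotate}
\Gamma(v_2,\dots,v_k,v_1)=\Gamma(\mathbf v)+f(e).
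\end{equation}
Suppose that an ordering $\mathbf v'$ of an edge $e'$ differs from $\mathbf v$ only in position $i$. After $i$ rotations the two orderings begin with the same tuple, so
\begin{equation}\label{eq:replace}
\Gamma(\mathbf v')-\Gamma(\mathbf v)=i\,(f(e)-f(e')).
\end{equation}

Let $a,b\in e$ be distinct. Choose $w\in N(e-a)\cap N(e-b)$, and note that $w\notin e$. Put $e_a=e-a+w$, $e_b=e-b+w$ and $D_e(a,b)=f(e_a)-f(e_b)$. If $a$ and $b$ are in positions $i$ and $j$ of $\mathbf v$, we can interchange them by replacing $a$ with $w$, then $b$ with $a$, and then $w$ with $b$. By~\eqref{eq:replace}, this changes $\Gamma$ by
\begin{equation}\label{eq:swap}
i(f(e)-f(e_a))+j(f(e_a)-f(e_b))+i(f(e_b)-f(e))=(j-i)D_e(a,b).
\end{equation}
Taking $i=1$ and $j=2$, we obtain
\begin{equation}\label{eq:D}
D_e(a,b)=g(b,a,v_3,\dots,v_{k-1})-g(a,b,v_3,\dots,v_{k-1}).
\end{equation}
So $D_e(a,b)$ does not depend on $w$, and $D_e(b,a)=-D_e(a,b)$.

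We claim that it does not depend on $e$ either. Let $e$ and $e'$ be edges containing $a$ and $b$. If $|e\cap e'|\ge k-1$, then~\eqref{eq:D} gives $D_e(a,b)=D_{e'}(a,b)$. Otherwise, pick $u\in e\setminus e'$ and $u'\in e'\setminus e$, and replace both by a common neighbour of $e-u$ and $e'-u'$. By the previous case this preserves both values, and it enlarges the intersection. The claim follows by induction, and we now write $D(a,b)$.

Next we show that all distinct vertices $a,b,c$ satisfy
\begin{equation}\label{eq:cocycle}
D(a,c)=D(a,b)+D(b,c).
\end{equation}
Suppose that they lie in an edge, and order it so that it starts with $abc$. We can reach $cba$ by one transposition, or by three via $bac$ and $bca$. So~\eqref{eq:swap} gives $2D(a,c)=D(a,b)+D(a,c)+D(b,c)$, which is~\eqref{eq:cocycle}. For $k\ge4$ this covers all triples. For $k=3$, the pairs $ab$, $bc$ and $ca$ have a common neighbour $w$, and~\eqref{eq:cocycle} follows from its instances for the edges $abw$, $bcw$ and $caw$.

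Fix a vertex $v_0$. By~\eqref{eq:cocycle}, there is $\omega$ with $\omega(v_0)=0$ and $D(a,b)=\omega(b)-\omega(a)$. By~\eqref{eq:swap}, the quantity $\Gamma(\mathbf v)+\sum_i i\,\omega(v_i)$ is invariant under transpositions, and therefore under rotation. Comparing this with~\eqref{eq:rotate}, we get
\[f(e)=\sum_{v\in e}\omega(v)-k\omega(v_1).\]
Since $v_1\in e$ is arbitrary, $k\omega$ is constant on each edge. Every vertex shares an edge with $v_0$, so $k\omega=0$.
\end{proof}

To find the function $g$ we need a connecting lemma. The case $t=k^2-k$ is~\cite[Lemma 2.3]{JK}, after discarding the $O(n^{t-k})$ walks with a repetition. (It goes back to R\"odl, Ruci\'nski and Szemer\'edi, and the proof in~\cite{JK} is due to Reiher.) For larger $t$, first extend $x$ greedily.

\begin{lemma}\label{lem:connect}
Let $k\ge3$, $t\ge k^2-k$ and $1/n\ll c\ll\alpha,1/t$. Let $x$ and $y$ be tuples in an $\alpha$-intersecting $k$-graph on $n$ vertices. Then there are at least $cn^{t-k+1}$ walks of length $t$ from $x$ to $y$ whose inner vertices are distinct and lie outside $x\cup y$.
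\end{lemma}

In particular, the inner vertices can be chosen to avoid any set of bounded size.

\begin{proof}[Proof of Proposition~\ref{prop:integral}]
Let $1/n\ll\gamma,1/\ell$, let $H$ have $n$ vertices and $\delta(H)\ge(1/2+\gamma)n$, and put $d=k^2-k$. Applying Lemma~\ref{lem:connect} with $t=\ell-1$, we can close any ordered edge into a copy of $C^k_\ell$. This proves the first assertion.

Let $A$ be the quotient of $\ZZ^{E(H)}$ by the subgroup generated by the copies of $C^k_\ell$ in $H$, and let $f$ be the quotient map. Then $H$ has an integral decomposition if and only if $f(H)=0$.

\begin{claim}
For disjoint tuples $x,y$ and $d\le t\le2d+1$, all paths $P$ of length $t$ from $x$ to $y$ have the same value $f(P)$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $P$ and $P'$ be two such paths. If $t\le d+1$, then $\ell-t\ge d$. So a single path from $y$ to $x$ closes both into copies of $C^k_\ell$, and $f(P)=f(P')$.

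Now let $t\ge d+2$. By comparing both with a third path, we may assume that $P$ and $P'$ have no common inner vertex. Replace the initial segment of length $d+1$ in $P$ by a path with the same ends and length, which starts with the first edge of $P'$ and whose other inner vertices are new. By the first case, $f(P)$ is unchanged. Now delete the common first edge and use induction on $t$.
\end{proof}

Denote this value by $\varphi_t(x,y)$. If $x,y,z$ are pairwise disjoint, $s,t\ge d$ and $s+t\le2d+1$, then
\begin{equation}\label{eq:add}
\varphi_{s+t}(x,z)=\varphi_s(x,y)+\varphi_t(y,z).
\end{equation}
Put $\kappa(x,y)=\varphi_{d+1}(x,y)-\varphi_d(x,y)$. The two ways of expanding $\varphi_{2d+1}(x,z)$ give $\kappa(x,y)=\kappa(y,z)$. Passing through two new tuples, we see that $\kappa$ is a constant.

For any tuples $x,x'$, consider $\varphi_d(o,x')-\varphi_d(o,x)$, where the tuple $o$ is disjoint from both. By~\eqref{eq:add}, it equals $\varphi_{2d}(o',x')-\varphi_{2d}(o',x)$ for every $o'$ disjoint from $o,x,x'$, so it does not depend on $o$. Hence it has the form $g(x')-g(x)$ for some function $g$. If $x$ and $x'$ are the first and last tuples of an ordered edge $e$, then
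\[f(e)=\varphi_{d+1}(o,x')-\varphi_d(o,x)=\kappa+g(x')-g(x).\]
Summing around a copy of $C^k_\ell$ gives $\ell\kappa=0$.

If $k=3$, assume also that $\delta(H)>2n/3$. Lemma~\ref{lem:gadget}, applied to $e\mapsto f(e)-\kappa$, yields $\omega$ with $k\omega=0$ and
\[f(H)=|E(H)|\,\kappa+\sum_{v}\deg_H(v)\,\omega(v).\]
If $H$ is $C^k_\ell$-divisible, then $\ell$ divides $|E(H)|$ and $k$ divides every vertex degree. So $f(H)=0$.
\end{proof}

\section{Embedding rooted hypergraphs}\label{sec:rooted}

From now on $H$ is a $k$-graph on $n$ vertices. A $k$-graph $J$ is \emph{rooted at $Z$} if $Z\subseteq V(J)\cap V(H)$ and no edge of $J$ lies inside $Z$. Its \emph{traces} are the sets $e\cap Z$ with $e\in J$. An \emph{embedding} of $J$ is an injective homomorphism into $H$ which fixes $Z$ pointwise. We call $J$ \emph{$c$-abundant} if it has at least $cn^{|V(J)\setminus Z|}$ embeddings. The \emph{$t$-blow-up} of $J$ arises by enlarging each vertex outside $Z$ to a class of $t$ vertices, consisting of itself and $t-1$ \emph{clones}, and replacing each edge by the corresponding complete $k$-partite $k$-graph.

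We use two standard facts. The first follows from Hoeffding's inequality and a union bound over the $(k-1)$-subsets of $Z\cup W$, as in~\cite[Section 6]{HLS}.

\begin{lemma}\label{lem:sample}
Let $1/n\ll1/M\ll\gamma,\eta,1/m$. If $\delta(H)\ge(d+\gamma)n$ and $|Z|\le m$, then all but an $\eta$-proportion of the $M$-sets $W\subseteq V(H)\setminus Z$ satisfy $\delta(H[Z\cup W])\ge(d+\gamma/2)|Z\cup W|$.
\end{lemma}

The second is the counting form of the theorem of Erd\H{o}s~\cite{Erdos} that $s$-partite $s$-graphs have Tur\'an density zero. It is applied to the $s$-partite $s$-graph formed by the embeddings of $J$, where $s=|V(J)\setminus Z|$.

\begin{lemma}\label{lem:blowup}
Let $1/n\ll c'\ll c,1/m,1/t$. If $J$ is $c$-abundant and has at most $m$ vertices, then its $t$-blow-up is $c'$-abundant.
\end{lemma}

Many abundant $k$-graphs can be embedded at once by a familiar random greedy argument; compare~\cite{BKLO,GKLO}.

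\begin{lemma}\label{lem:embed}
Let $1/n\ll\theta\ll\eps,c,1/m$, and let $X$ be a $k$-graph with $\Delta(X)\le\theta n$. Let $J_1,J_2,\dots$ be finitely many $c$-abundant rooted $k$-graphs with at most $m$ vertices each. Suppose that each set $T$ is a trace of at most $\theta n^{k-|T|}$ of them. Then they have edge-disjoint embeddings into $H-X$ whose union has maximum codegree at most $\eps n$.
\end{lemma}

\begin{proof}
We may assume that $\eps\ll c,1/m$. Embed the $J_i$ in turn, each uniformly at random among the embeddings which avoid $X$ and the edges used before. Stop if the used edges have maximum codegree greater than $\eps n/2$.

Suppose that we reach $J_i$ and that it has $s$ non-root vertices. Each of its edges has a non-root vertex, so at most $2^m\eps n^s\le cn^s/2$ embeddings are unavailable. Thus a given $k$-set $e$ is used in this step with conditional probability at most $\sum_T Cn^{|T|-k}$, where $C=2^{m+1}k!/c$ and $T$ runs over the traces of $J_i$ inside $e$. Over all steps, these bounds add up to at most $2^kC\theta$.

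So, for a $(k-1)$-set $S$, the conditional probabilities of using an edge containing $S$ add up to at most $2^kC\theta n$. By Freedman's inequality (see~\cite[Lemma 3.3]{JKS}), with probability $1-o(1)$ every $S$ is involved in at most $2^{k+1}C\theta n$ steps. Its degree is then at most $2^{k+1}mC\theta n\le\eps n/2$, so the process does not stop early.
\end{proof}

The condition on traces holds, for instance, if the traces of each $J_i$ lie in edges of a $k$-graph $G_i$, and the multigraph $\sum_iG_i$ has maximum codegree at most $\theta n$.

The next construction is taken from~\cite{GKLO,DP}. Let $e$ be a $k$-set. An \emph{anti-edge} $\nabla e$ is a $k$-graph rooted at $e$ such that $e+\nabla e$ is a copy of $F$. A \emph{fake edge} $\nabla^2e$ is obtained from an anti-edge by replacing every $f\in\nabla e$ with an anti-edge $\nabla f$, using new vertices each time. It is also rooted at $e$, and
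\begin{equation}\label{eq:fake}
\nabla^2e-e=\sum_{f\in\nabla e}(f+\nabla f)-(e+\nabla e).
\end{equation}
Hence replacing $e$ by $\nabla^2e$, or $-e$ by $\nabla e$, preserves $F$-divisibility.

\begin{lemma}\label{lem:fake}
Let $1/n\ll c\ll\gamma$ and $\delta(H)\ge(\dcov_F+\gamma)n$. Then every $k$-set $e\subseteq V(H)$, whether or not it is an edge, has a $c$-abundant anti-edge and a $c$-abundant fake edge.
\end{lemma}

\begin{proof}
Let $c\ll1/M\ll\gamma$. By Lemma~\ref{lem:sample}, for at least half of the $M$-sets $W$ there is a copy of $F$ through $e$ in $(H\cup\{e\})[e\cup W]$. By double counting, $e$ lies in $\Omega(n^{|V(F)|-k})$ copies of $F$ in $H\cup\{e\}$. Apply the same bound to each further edge of each such copy. Both statements follow, since there are boundedly many isomorphism types of anti-edges and fake edges rooted at $e$.
\end{proof}

\section{Absorption}\label{sec:absorption}

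In this section we prove the following absorbing lemma.

\begin{lemma}\label{lem:absorb}
Let $1/n\ll p\ll\eps,\gamma$ and $\delta(H)\ge(\max\{\dcov_F,\dint_F\}+\gamma)n$. Let $X\subseteq H$ with $\Delta(X)\le pn$. Then there is $A\subseteq H-X$ with $\Delta(A)\le\eps n$ such that $A\cup L$ has an $F$-decomposition for every $F$-divisible $L\subseteq X$, including $L=\emptyset$.
\end{lemma}

Put $q=k-1+k!\,g_0\cdots g_{k-1}$ and $N=\prod_{i<k}\binom{q-i}{k-i}$. Then $g_i$ divides $\binom{q-i}{k-i}$ for all $i<k$. So $K^k_q$ is $F$-divisible, and every $g_i$ divides $N$.

\subsection{Correcting degrees}

An $i$-vector is \emph{null} if all sets of fewer than $i$ vertices have degree zero. An $i$-octahedron on $[n]$ is \emph{short} if $|a_j-b_j|<2i$ for all $j$. The next lemma is a variant of a result of Graver and Jurkat~\cite{GJ}.

\begin{lemma}\label{lem:octahedra}
Every null $i$-vector $z$ on $[n]$ is an integer combination of short $i$-octahedra.
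\end{lemma}

\begin{proof}
We first ignore shortness and use induction on $n$. The case $i=0$ is trivial. If $n<2i$, then inclusion--exclusion gives $z(e)=\sum_{S\subseteq[n]\setminus e}(-1)^{|S|}\deg_z(S)=0$ for all $e$. Let $n\ge2i$. The link of the vertex $n$ is null, so it is a combination of $(i-1)$-octahedra on $[n-1]$. Multiply each of them by $(n-b)$, for a vertex $b<n$ which it does not use, and subtract the result from $z$. What remains is a null vector on $[n-1]$.

Finally, if $|a_j-b_j|\ge2i$, then some vertex $u$ between $a_j$ and $b_j$ is not in the octahedron. Write $(a_j-b_j)=(a_j-u)+(u-b_j)$ and repeat.
\end{proof}

The vectors in the following lemma play the part of the degree shifters in~\cite{GKLO}.

\begin{lemma}\label{lem:shift}
There is a constant $C$ such that, for large $n$, there is a family $\cY$ of $F$-divisible vectors on $[n]$ with the following properties.
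\begin{enumerate}[label={\rm(\roman*)}]
\item Each member is supported on at most $C$ sets, and the multigraph formed by all the supports has maximum codegree at most $C\log^2n$.
\item For every $F$-divisible vector $z$ on $[n]$, there is an integer combination $z'$ of members of $\cY$ such that $z-z'$ is null.
\end{enumerate}
The same holds if $F$ is replaced by a single edge, in which case every vector is divisible.
\end{lemma}

\begin{proof}
For $0\le i<k$, fix an integer combination $y_i$ of links of $i$-sets in $F$ with $\deg_{y_i}(\emptyset)=g_i$. For every short $i$-octahedron $O$, independently place a copy of $y_i$ uniformly at random outside $O$, and put $O\cdot y_i$ into $\cY$. By~\eqref{eq:product}, this vector is $F$-divisible, its degrees on sets of size less than $i$ vanish, and its degrees on $i$-sets are given by $g_iO$.

Suppose that a $(k-1)$-set $S$ lies in a set in the support of $O\cdot y_i$. Then $S$ meets $i$ or $i-1$ of the pairs of $O$. There are boundedly many short octahedra of the first kind. There are $O(n)$ of the second kind, and for each of them $y_i$ is placed so as to meet $S$ with probability $O(1/n)$. So (i) holds with high probability, by Chernoff's inequality.

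For (ii), suppose that the degrees of $z$ vanish on all sets of size less than $i$, where $i<k$. Then $T\mapsto\deg_z(T)/g_i$ is a null $i$-vector. By Lemma~\ref{lem:octahedra}, we can subtract a combination of the vectors $O\cdot y_i$ so that the degrees of the $i$-sets vanish too. Do this for $i=0,\dots,k-1$.
\end{proof}

\begin{lemma}\label{lem:divisible}
Let $1/n\ll\eps,\gamma$ and $\delta(H)\ge(\dcov_F+\gamma)n$. Then there are edge-disjoint $D_1,\dots,D_N\subseteq H$ such that $\Delta(\bigcup_jD_j)\le\eps n$ and each $H-D_j$ is $F$-divisible.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:shift}, for a single edge, to $z=H$. Reducing the entries of $z'$ modulo $N$ gives a multigraph $Y$ with $\Delta(Y)=O(\log^2n)$ such that the vector $H-Y$ is $F$-divisible. By Lemmas~\ref{lem:embed} and~\ref{lem:fake}, we can embed $N$ fake edges for each edge of $Y$, all edge-disjoint, within the codegree bound. Let $D_j$ be the union of the $j$th ones.
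\end{proof}

\begin{lemma}\label{lem:lattice}
Let $1/n\ll\gamma,1/m$ and $\delta(H)\ge(\max\{\dcov_F,\dint_F\}+\gamma)n$. Then every $F$-divisible $G\subseteq H$ with at most $m$ vertices is an integer combination of copies of $F$ in $H$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:divisible}, there is a spanning $F$-divisible $H'\subseteq H-G$ with $\delta(H')\ge(\dint_F+\gamma/2)n$. Both $H'\cup G$ and $H'$ have integral $F$-decompositions. Take their difference.
\end{proof}

\subsection{Absorbing a bounded subgraph}

An \emph{absorber} for $G\subseteq H$ is a $k$-graph $A$ rooted at $V(G)$ such that $A$ and $A\cup G$ have $F$-decompositions and every trace of $A$ lies in an edge of $G$.

\begin{lemma}\label{lem:small}
Let $1/n\ll c,1/m'\ll\gamma,1/m$ and $\delta(H)\ge(\max\{\dcov_F,\dint_F\}+\gamma)n$. Then every $F$-divisible $G\subseteq H$ with at most $m$ vertices has a $c$-abundant absorber with at most $m'$ vertices.
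\end{lemma}

\begin{proof}
In this proof, the constants implicit in `bounded' and `abundant' depend only on $F$, $\gamma$ and $m$. Let $Z=V(G)$ and $d=\max\{\dcov_F,\dint_F\}$.

We construct two families $\cP^+$ and $\cP^-$ of copies of $F$. The members of $\cP^+$ are edge-disjoint, with union $P^+$. The members of $\cP^-\cup\{G\}$ are edge-disjoint, with union $P^-$. The $k$-graph $J=(P^+\cup P^-)-G$ is rooted at $Z$, bounded and abundant, and its traces lie in edges of $G$. The \emph{defect} $z=P^--P^+$ is an $F$-divisible vector with entries in $\{0,1,-1\}$. Once $z=0$, the union of $\cP^-$ is the required absorber.

Start with $\cP^-=\emptyset$ and $\cP^+=\{e+\nabla e:e\in G\}$, where the anti-edges come from Lemma~\ref{lem:fake} and have disjoint sets of new vertices. Then each edge in the support of $z$ has at most $k-1$ vertices in $Z$. Suppose that, for some $0\le i<k$, each edge in the support has at most $i$ vertices in $Z$. We will enlarge the families so that each has fewer than $i$. After the round with $i=0$ we have $z=0$.

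\medskip\noindent\textbf{Step 1: an integral solution in each link.}
Add a set $W$ of $M$ new vertices, where $M$ is a constant much larger than $|V(J)|$. Extend the embeddings of $J$ in all possible ways to injections of $V(J)\cup W$. By Lemma~\ref{lem:sample}, at least half of these injections have the following property: for every $T\subseteq Z$, the image of $V_T=T\cup(V(J)\setminus Z)\cup W$ induces a $k$-graph of minimum codegree at least $(d+\gamma/2)|V_T|$. A positive proportion of them induce the same labelled $k$-graph on $V(J)\cup W$. Delete its edges inside $Z$ and call the result $J^*$. Then $J^*$ contains $J$ and is abundant.

Let $T\subseteq Z$ be an $i$-set whose link $y$ in $z$ is non-zero. Then $y$ is supported on $V(J)\setminus Z$, and $T$ is a trace of $J$. Choose distinct vertices $v'\in W$ for $v\in T$, and put $z'=\prod_{v\in T}(v-v')\cdot y$. This vector is $F$-divisible by~\eqref{eq:product}, and it agrees with $z$ on the $k$-sets containing $T$.

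Replace each $e$ with $z'(e)=1$ by a fake edge, and each $e$ with $z'(e)=-1$ by an anti-edge. By Lemma~\ref{lem:fake}, we can find these in $J^*[V_T]$, with all new vertices distinct and previously unused in $W$. Their union $G'$ is $F$-divisible, and its order is bounded independently of $M$. By Lemma~\ref{lem:lattice}, $G'$ is an integer combination of copies of $F$ in $J^*[V_T]$.

By~\eqref{eq:fake}, $G'-z'$ is also a combination of copies of $F$. The copies arising from a set $e\supseteq T$ lie in $J^*[V_T]$, where we choose each fake edge together with its anti-edge as in the proof of Lemma~\ref{lem:fake}. The other copies do not contain $T$. Hence there is a multiset $\mathcal S$ of signed copies of $F$ in $J^*[V_T]$, each with an edge containing $T$, whose sum agrees with $z$ on all $k$-sets containing $T$. There are boundedly many possibilities for $J^*$, $z$ and $T$, so we may take $\mathcal S$ to be bounded.

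\medskip\noindent\textbf{Step 2: removing repeated edges.}

\begin{claim}\label{claim:clean}
A bounded blow-up of $J^*$ contains a family of signed copies of $F$, each meeting $Z$ in $T$, such that the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item An edge $e$ without clones occurs in the family if and only if $e\supseteq T$ and $z(e)\ne0$. It then occurs once, with sign $z(e)$.
\item An edge with a clone occurs at most once with each sign. If it contains $T$, then it occurs with both signs or not at all.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
A \emph{block} $B$ is either one signed copy of $F$ containing $T$, or two copies of opposite signs whose vertex sets intersect exactly in a common edge containing $T$. Let $D$ be the set of edges which contain $T$ and lie in exactly one copy of $B$. For $u\in V(B)\setminus T$, let $D_u=\{f\in D:u\in f\}$. For $I\subseteq D$, let $\psi_I$ fix $T$ and send each $u\in V(B)\setminus T$ to
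\[\psi_I(u)=(u,I\setminus D_u).\]
Here $(u,\emptyset)$ is $u$ itself, and the other pairs stand for distinct unused clones in the class of $u$. To \emph{expand} $B$ is to replace it by the blocks $\psi_I(B)$ with $\emptyset\ne I\subseteq D$, where the signs in $\psi_I(B)$ are multiplied by $(-1)^{|I|+1}$.

For edges $f,f'$ of $B$, we have $\psi_I(f)=\psi_{I'}(f')$ if and only if $f=f'$ and every member of $I\triangle I'$ contains $f\setminus T$. A member of $D$ has only $k-i$ vertices outside $T$, so it can contain $f\setminus T$ only if it equals $f$. Thus, for $I\ne I'$, the only coincidences are those with $f=f'\in D$ and $I\triangle I'=\{f\}$. As $\psi_\emptyset$ is the identity, expansion has the following effect.
\begin{itemize}
\item Each $f\in D$ occurs once, in $\psi_{\{f\}}(B)$, with its former sign.
\item Every other edge of the new blocks has a new clone. It occurs once with each sign if it contains $T$, and once altogether if it does not.
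\end{itemize}

Expand every member of $\mathcal S$. Now (b) holds. Each edge $e$ without clones which occurs contains $T$, and for every clone-free $e\supseteq T$ the signs of its occurrences add up to $z(e)$. A copy containing such an edge $e$ consists of $e$ and clones, and two such copies share no clone. So, for each $e$, we can pair all but $|z(e)|$ of these copies into blocks. Expanding these blocks preserves (b) and removes the paired occurrences of $e$, which gives (a).
\end{proof}

Apply the claim for every $T$ as in Step 1, with disjoint sets of clones. Add the positive copies to $\cP^+$ and the negative ones to $\cP^-$. An edge with $z(e)=1$ was not in $P^+$, and one with $z(e)=-1$ was not in $P^-$. So edge-disjointness is preserved by (a) and (b). The copies added for $T$ cancel the defect on the edges containing $T$, and their other edges have fewer than $i$ vertices in $Z$. Their traces lie in $T$, and so in an edge of $G$. Finally, the new $J$ lies in a bounded blow-up of $J^*$, so it is abundant by Lemma~\ref{lem:blowup}.
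\end{proof}

\subsection{Proof of Lemma~\ref{lem:absorb}}

We need the refined omni-absorber theorem. It is applied only in an auxiliary complete $k$-graph.

\begin{theorem}[Delcourt and Postle~\cite{DP}]\label{thm:DP}
For all $q>k$ there is a constant $C$ such that the following holds. For every $X\subseteq K^k_n$ with $\Delta(X)\le n/C$, there are $A\subseteq K^k_n-X$ and a family $\mathcal K$ of copies of $K^k_q$ in $X\cup A$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $\Delta(A)\le C\max\{\Delta(X),n^{1-1/k}\log n\}$;
\item every edge lies in at most $C$ members of $\mathcal K$;
\item for every $K^k_q$-divisible $L\subseteq X$, some members of $\mathcal K$ decompose $L\cup A$.
\end{enumerate}
\end{theorem}

We first adapt it to $F$-divisibility. Below, parallel edges are treated as different objects, and $+$ denotes the disjoint union of edge sets.

\begin{lemma}\label{lem:refine}
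There is a constant $C$ such that the following holds for $1/n\ll p\ll\eps$. For every $X\subseteq K^k_n$ with $\Delta(X)\le pn$, there are a multigraph $R$ on the same vertices with $\Delta(R)\le\eps n$ and a family $\cQ$ of $F$-divisible submultigraphs of $X+R$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item each member of $\cQ$ has at most $C$ edges, and each edge lies in at most $C$ members;
\item for every $F$-divisible $L\subseteq X$, some members of $\cQ$ partition $L+R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\ll p'\ll\eps$, and take $\cY$ from Lemma~\ref{lem:shift}. Reducing the entries of $y\in\cY$ modulo $N$ gives an $F$-divisible multigraph $\bar y$. Let $R_1$ consist of $N$ parallel copies of each $\bar y$, and put $X_1=X+R_1$.

In this proof only, form anti-edges and fake edges with respect to $K^k_q$. By Lemma~\ref{lem:embed}, we can embed the $k$-graphs $\nabla e\cup\nabla^2e$, for $e\in X_1$, edge-disjointly into $K^k_n$ with maximum codegree at most $p'n$. Let $R_2$ be the union of the $\nabla e$, and let $X_2$ be the union of the $\nabla^2e$. Apply Theorem~\ref{thm:DP} to $X_2$ to obtain $A$ and $\mathcal K$. Put $R=R_1+R_2+X_2+A$. Let $\cQ$ consist of the copies of the $\bar y$, the cliques $e+\nabla e$ for $e\in X_1$, the cliques $f+\nabla f$ for $f\in R_2$, and the members of $\mathcal K$. Then (i) and the codegree bound hold.

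Let $L\subseteq X$ be $F$-divisible. By Lemma~\ref{lem:shift}(ii), we can add fewer than $N$ copies of each $\bar y$ to $L$ so that all sets of size less than $k$ have degree divisible by $N$. The resulting $L_1\subseteq X_1$ is $K^k_q$-divisible. Select the remaining copies of the $\bar y$. For $e\in L_1$, select $e+\nabla e$. For $e\in X_1-L_1$, select $f+\nabla f$ for all $f\in\nabla e$. The part of $L+R$ still uncovered is $A+\sum_{e\in L_1}\nabla^2e$. By~\eqref{eq:fake}, the sum is a $K^k_q$-divisible subgraph of $X_2$, so members of $\mathcal K$ complete the partition.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Let $p\ll p_1\ll p_2\ll\eps,\gamma$. Take $R$ and $\cQ$ from Lemma~\ref{lem:refine}, with $\Delta(R)\le p_1n$. By Lemmas~\ref{lem:embed} and~\ref{lem:fake}, we can embed a fake edge for every edge of $R$, edge-disjointly into $H-X$, so that their union $R'$ has $\Delta(R')\le p_2n$.

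For $Q\in\cQ$, let $Q'$ be obtained by replacing its edges from $R$ with their fake edges. Then $Q'$ is a bounded $F$-divisible subgraph of $X\cup R'$, and each edge lies in at most $C$ of the $Q'$. By Lemmas~\ref{lem:small} and~\ref{lem:embed}, the $Q'$ have edge-disjoint absorbers $A_Q$ in $H-X-R'$ whose union has maximum codegree at most $\eps n/2$. Put $A=R'\cup\bigcup_QA_Q$.

If $L\subseteq X$ is $F$-divisible, then some of the $Q'$ partition $L\cup R'$. Decompose $Q'\cup A_Q$ for these $Q$, and $A_Q$ for all others.
\end{proof}

\section{Near-decompositions}\label{sec:near}

An \emph{$\eta$-near $F$-decomposition} of $H$ is a set of edge-disjoint copies of $F$ such that the uncovered edges have maximum codegree at most $\eta n$. Let $\dnear_F$ be the supremum over $\eta>0$ of the thresholds for its existence. We use a special case of a theorem of Ehard, Glock and Joos~\cite{EGJ}, in the weighted form of~\cite[Corollary 3.6]{JKS}.

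\begin{theorem}\label{thm:nibble}
Let $1/n\ll\eta,1/r,1/a$. Let $\mathcal H$ be an $r$-graph with at most $n^a$ edges, which have weights in $[n^{-a},1]$. Suppose that the edges through any vertex have total weight at most $1$, and that those through any two vertices have total weight at most $n^{-1/2}$. Let $\mathcal E$ be a family of at most $n^a$ sets of edges, where each $E\in\mathcal E$ has weight $w(E)\ge n^{1/2}$. Then some matching in $\mathcal H$ contains at least $(1-\eta)w(E)$ edges of every $E\in\mathcal E$.
\end{theorem}

\begin{lemma}\label{lem:near}
We have $\dnear_F\le\delta^*_F$.
\end{lemma}

\begin{proof}
Let $1/n\ll1/M\ll\eta,\gamma$ and $\delta(H)\ge(\delta^*_F+\gamma)n$. For each $M$-set $W$ with $\delta(H[W])\ge(\delta^*_F+\gamma/2)M$, fix a fractional $F$-decomposition of $H[W]$. Add them up and divide by $\binom{n-k}{M-k}$. By Lemma~\ref{lem:sample}, the copies of $F$ through any edge have total weight between $1-\eta$ and $1$. Those through two given edges have total weight at most $M/n$. Put $a=|V(F)|$ and discard the copies of weight less than $n^{-a}$, whose total weight is at most $1$.

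Let $\mathcal H$ have vertex set $E(H)$, with the remaining copies as its edges. For a $(k-1)$-set $S$ and $j\ge1$, let $E_{S,j}$ be the set of copies in which $S$ has degree $j$. Then $\sum_jj\,w(E_{S,j})\ge(1-\eta)\deg_H(S)-O(1)$. Apply Theorem~\ref{thm:nibble} to those $E_{S,j}$ which have weight at least $n^{1/2}$. The matching covers at least $(1-\eta)^2\deg_H(S)-O(n^{1/2})$ of the edges containing $S$. So it is a $3\eta$-near $F$-decomposition.
\end{proof}

For $k$-partite tight cycles we can argue directly.

\begin{lemma}\label{lem:partite}
If $k\ge3$, $\ell\ge2k^2$ and $k\mid\ell$, then $\dnear_{C^k_\ell}\le1/2$.
\end{lemma}

\begin{proof}
Let $1/n\ll\eta_0\ll\dots\ll\eta_{k-1}\ll\theta\ll p\ll\eta,\gamma$ and $\delta(H)\ge(1/2+\gamma)n$. Keeping each edge with probability $p$, we find a $p^2\gamma$-intersecting $X\subseteq H$ with $\Delta(X)\le2pn$. Remove a maximal set of edge-disjoint copies of $C^k_\ell$ from $H-X$, and call the rest $L_0$. As $C^k_\ell$ is $k$-partite, $L_0$ has at most $\eta_0n^k$ edges by~\cite{Erdos}.

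For $i=1,\dots,k-1$, we find $L_i\subseteq L_{i-1}$ in which all $i$-sets have degree at most $\eta_in^{k-i}$. Call an $i$-set \emph{heavy} if it violates this bound in $L_{i-1}$. Each $(i-1)$-set lies in at most $k\eta_{i-1}n/\eta_i$ heavy sets. As long as some $i$-set $T$ violates the bound in the current $k$-graph, its link contains a path $u_1\cdots u_{2(k-i)}$. (This follows from~\cite{Erdos}, and is trivial if $i=k-1$.) Order $T$ arbitrarily, and remove the edges of the path
\[u_1\cdots u_{k-i}\,T\,u_{k-i+1}\cdots u_{2(k-i)}.\]
Let $L_i$ be what is left at the end.

Suppose that a $(k-1)$-set $S$ is the first or last tuple of a path removed in round $i$. Then the path has an edge $S+v$ such that $v$ forms a heavy set with $i-1$ vertices of $S$. The paths are edge-disjoint. So, over all rounds, $S$ is an end of at most $\sum_i2^kk\eta_{i-1}n/\eta_i\le\theta n$ paths.

By Lemma~\ref{lem:connect}, each removed path $P$ is completed to a copy of $C^k_\ell$ by a $k$-graph which is rooted at $V(P)$ and $c$-abundant in $X$, where $\theta\ll c$. Its traces lie in the end tuples of $P$. So Lemma~\ref{lem:embed} completes all the paths edge-disjointly within $X$. The uncovered edges lie in $L_{k-1}\cup X$, which has maximum codegree at most $\eta n$.
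\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{lemma}\label{lem:main}
We have $\delta_F\le\max\{\dnear_F,\dcov_F,\dint_F\}$.
\end{lemma}

\begin{proof}
Let $d$ be this maximum, and let $1/n\ll\eta\ll c\ll p\ll\gamma$. Let $H$ be $F$-divisible with $\delta(H)\ge(d+\gamma)n$. Form $X\subseteq H$ by keeping each edge independently with probability $p/2$. With high probability $\Delta(X)\le pn$.

For each $e\in H$, fix an anti-edge as in Lemma~\ref{lem:fake}, and put $s=|V(F)|-k$. For $j\ge1$, there are $O(n^j)$ edges with $j$ vertices outside $e$, and each is used by $O(n^{s-j})$ embeddings of $\nabla e$. The squares of these numbers add up to $O(n^{2s-1})$. By McDiarmid's inequality, we may therefore fix $X$ so that every $\nabla e$ is $c$-abundant in $X$.

Take $A$ from Lemma~\ref{lem:absorb}, with $\Delta(A)\le\gamma n/4$. Then $H-X-A$ has an $\eta$-near $F$-decomposition. By Lemma~\ref{lem:embed}, its uncovered edges extend to edge-disjoint copies of $F$ whose other edges lie in $X$. What remains of $H$ is $A\cup L$ for some $L\subseteq X$. Both $A\cup L$ and $A$ are $F$-divisible, and hence so is $L$. Thus $A\cup L$ has an $F$-decomposition.
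\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $\dcov_F\le\delta^*_F$, Lemmas~\ref{lem:near} and~\ref{lem:main} give $\max\{\delta_F,\dcov_F\}\le\max\{\delta^*_F,\dint_F\}$. As $\dint_F\le\delta_F$, it remains to find a fractional $F$-decomposition of $H$ when $\delta(H)\ge(\max\{\delta_F,\dcov_F\}+\gamma)n$.

Let $1/n\ll p\ll\gamma$. Take $D_1,\dots,D_N$ from Lemma~\ref{lem:divisible}, so that their union $D$ has $\Delta(D)\le pn$. The vector $D=N\cdot H-\sum_j(H-D_j)$ is $F$-divisible. By Lemma~\ref{lem:absorb}, there is $A\subseteq H-D$ with $\Delta(A)\le\gamma n/4$ such that $A$ and $A\cup D$ have $F$-decompositions. Now
\[N\cdot H=(A\cup D)+(H-D_1-A)+\sum_{j=2}^N(H-D_j).\]
Each term after the first is $F$-divisible and has minimum codegree at least $(\delta_F+\gamma/2)n$. So all the terms have $F$-decompositions. Give each copy of $F$ in them weight $1/N$.
\end{proof}

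\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Let $F=C^k_\ell$. By Proposition~\ref{prop:integral} and Theorem~\ref{thm:LPS}, we have $\dcov_F\le1/2\le\delta_F$. So Theorem~\ref{thm:general} gives $\delta_F=\max\{\delta^*_F,\dint_F\}$.

If $k\ge4$, then $\dint_F\le1/2\le\delta^*_F$ by Propositions~\ref{prop:integral} and~\ref{prop:lower}, which proves (i). If also $k\mid\ell$, then Lemmas~\ref{lem:partite} and~\ref{lem:main} give $\delta_F\le1/2$, which proves (ii). If $k=3$, then $\dint_F\le2/3$ by Proposition~\ref{prop:integral}, and $\delta_F\ge\delta^{(3)}_{\mathrm{cycle}}=2/3$ by Theorem~\ref{thm:LPS} and~\cite{PS}. This proves (iii).
\end{proof}

Theorem~\ref{thm:euler} follows from Theorem~\ref{thm:LPS} and Theorem~\ref{thm:cycles}(ii) with $\ell=2k^2$.

\section{Remarks and further directions}\label{sec:remarks}

The term $\dcov_F$ appears in Theorem~\ref{thm:general} because $\delta^*_F$ refers to all host $k$-graphs, while $\delta_F$ refers only to divisible ones. An edge which lies in no copy of $F$ might acquire one when the host is made divisible. We do not know whether this can affect the threshold.

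\begin{question}
Is $\dcov_F\le\delta_F$ for every $k$-graph $F$?
\end{question}

A positive answer would give $\delta_F=\max\{\delta^*_F,\dint_F\}$ in all cases. It would also be worthwhile to compute $\dint_F$ for other families, such as complete and complete $k$-partite $k$-graphs.

The assumption $\ell\ge2k^2$ enters only through the length of the walks in Lemma~\ref{lem:connect}. In graphs, $C_4$ is the only even cycle whose threshold differs from $1/2$, which suggests the following problem.

\begin{question}
Given $k\ge4$, what is the least multiple $\ell>k$ of $k$ such that $\delta_{C^k_\ell}=1/2$?
\end{question}

Finally, our arguments need a linear surplus in the codegree.

\begin{question}
For $k\ge4$, does $\delta(H)\ge n/2+O(1)$ force a tight Euler tour when all vertex degrees of $H$ are divisible by $k$?
\end{question}

\end{document}
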